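\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\epsilon}
\newcommand{\trans}{\mathrm{trans}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\col}{col}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corr}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[defn]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Effective polylogarithmic bounds for the Pfaffian closure]{Effective polylogarithmic bounds and sharp o-minimality for the Pfaffian closure}
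\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an effective form of Wilkie's conjecture for all sets definable from unrestricted Pfaffian functions, and more generally for the Pfaffian closure of the real field. The bound is polynomial in the logarithm of the height, in the degree of the points and in the degrees of the defining functions. To obtain it we show that the Pfaffian closure of a sharply o-minimal structure is sharply o-minimal, and we give $C^r$-parameterizations whose size is polynomial in $r$.
\end{abstract}
\keywords{Pfaffian closure, sharp o-minimality, effectivity, rational points, Wilkie's conjecture, parameterization}
\subjclass[2020]{03C64 (Primary), 11U09, 14G05 (Secondary)}
\maketitle

\section{Introduction}\label{sec:intro}

Let $X\subseteq\R^n$. Write $X^{\alg}$ for the union of the infinite connected semialgebraic subsets of $X$, and put $X^{\trans}=X\setminus X^{\alg}$. For $g,T\geq1$, let $X(g,T)$ consist of the points $x\in X$ with $[\Q(x):\Q]\leq g$ whose coordinates have absolute multiplicative Weil height at most $T$. Pila and Wilkie \cite{PW} proved that if $X$ is definable in an o-minimal expansion of the real field, then $\#X^{\trans}(1,T)\leq c(X,\e)T^{\e}$ for each $\e>0$. Their constant is not effective. In the same paper Wilkie conjectured that, for sets definable in $\R_{\exp}$, a power of $\log T$ can take the place of $T^\e$.

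Pfaffian functions are a natural setting for both questions. Jones and Thomas \cite{JT} made $c(X,\e)$ effective for surfaces implicitly defined from Pfaffian functions. They allowed the functions to be unrestricted, by exhausting the surface with restricted ones of the same complexity. Binyamini, Jones, Schmidt and Thomas \cite{BJST} extended this to every set definable in $\R_{\mathrm{Pfaff}}$, the expansion of the real field by all unrestricted Pfaffian functions. Their bound still has the form $cT^\e$, and for general definable sets $c$ is not shown to be polynomial in the degrees.

Polylogarithmic bounds come from \emph{sharp o-minimality} \cite{BN22,BNZ22}, in which each definable set has a format and a degree, and finiteness statements hold with bounds polynomial in the degree. Binyamini and Vorobjov \cite{BV} established this property for restricted Pfaffian functions. Binyamini, Novikov and Zak \cite{BNZ24} then proved effective polylogarithmic bounds in the restricted setting. By exhaustion these extend to sets with an \emph{existential} definition in terms of unrestricted Pfaffian functions, and this settled Wilkie's conjecture, since $\R_{\exp}$ is model complete. Recently Binyamini, Carmon and Novikov \cite{BCN} proved that $\R_{\exp}$, even with the restricted sine added, is sharply o-minimal, and made the counting theorem there uniform. Their method rests on preparation theorems special to the exponential function.

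The exhaustion argument does not pass through a negation, and $\R_{\mathrm{Pfaff}}$ is not known to be model complete. To our knowledge, no polylogarithmic bound, even an ineffective one, was known for its general definable sets. Our main result (Corollary \ref{cor:main}) gives an effective one throughout the Pfaffian closure of the real field. The following special case needs no further terminology beyond Definition \ref{def:pfaff}.

\begin{theorem}\label{thm:intro}
Let $F,D$ be positive integers, and let $X\subseteq\R^n$ be defined by a formula
\[
Q_1y_1\cdots Q_my_m\;\Phi(x,y),\qquad Q_i\in\{\exists,\forall\},\quad n+m\leq F,
\]
where $\Phi$ is a Boolean combination of at most $D$ sets $\{f=0\}$ or $\{f>0\}$. Suppose that each $f$ is Pfaffian, of order at most $F$ and degree at most $D$, on a product of open intervals, bounded or not. There is a constant $\gamma$, effectively computable from $F$ alone, such that
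\[
\#X^{\trans}(g,T)\leq (D+g+\log T)^{\gamma}\qquad\text{for all }g,T\geq1.
\]
\end{theorem}

Every set definable in $\R_{\mathrm{Pfaff}}$ has such a description. The shape of the bound cannot be improved: the product of $k$ copies of the graph of $2^x$ has no algebraic part and contains at least $(\log_2T)^k$ rational points of height at most $T$. We do not try to find the best exponent. The main ingredient is the following.

\begin{theorem}\label{thm:introsharp}
The Pfaffian closure of a sharply o-minimal structure is sharply o-minimal. In particular, $\R_{\mathrm{Pfaff}}$ is sharply o-minimal.
\end{theorem}

This is a sharp form of the theorems of Wilkie \cite{Wil99} and Speissegger \cite{Spe}. It also confirms the expectation in \cite[\S1]{Bin} that the conjectured sharp o-minimality of $\R_{\mathrm{LN,PF}}$ would follow from that of $\R_{\mathrm{LN}}$. Unlike \cite{BCN}, it gives no description of definable functions by terms.

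The second ingredient is a $C^r$-parameterization theorem in which the number of charts is polynomial in both $r$ and the degree (Theorem \ref{thm:param}). The parameterization in \cite{BJST} is not polynomial in $r$. That in \cite{BNZ24} covers a set only up to distance $\e$, at a cost polynomial in $|\log\e|$. Complex analytic methods give polynomial bounds for semialgebraic sets \cite{BN19}; see \cite{Car} for their extension to certain reducts of $\R_{\mathrm{an}}$.

To prove Theorem \ref{thm:introsharp} we study the sets which can be exhausted by limits of compact Pfaffian sets of bounded complexity. Increasing unions of Hausdorff limits were used in this context by Lion and Rolin \cite{LR} and by Speissegger \cite{Spe}, and Gabrielov's limit sets \cite{Gab} are closely related. We do not require the approximating sets to form a definable family, and this allows a limit to keep the complexity of its terms. As in \cite{Wil99}, the key to taking complements is to enclose boundaries in nowhere dense sets of the same class. As in \cite{BV}, we treat connected components as a basic operation, so that the format does not depend on the number of sheets of a projection. Lemma \ref{lem:cover} supplies a discriminant which also has this property.

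Section \ref{sec:prelims} contains definitions and a form of Khovanskii's bound. In Section \ref{sec:decomp} we prove an abstract cell decomposition theorem, and in Section \ref{sec:closure} we deduce Theorem \ref{thm:introsharp}. Section \ref{sec:jets} treats derivatives of high order and Section \ref{sec:param} treats parameterization. The counting results are in Section \ref{sec:counting}. The proofs rely only on basic o-minimality \cite{vdD}, standard complexity bounds for semialgebraic sets, and Liouville's inequality.

\section{Preliminaries on Pfaffian functions and sharp structures}\label{sec:prelims}

We write $O_F(1)$ for a quantity bounded by an effectively computable function of $F$, and $\poly_F(D_1,\dots,D_k)$ for a quantity at most $(1+D_1+\dots+D_k)^{O_F(1)}$. When a hypothesis contains bounds of this shape they need not be computable, and effectivity is then meant relative to them. Distances are taken in the sup norm. We write $X^\e$ for the closed $\e$-neighbourhood of $X$, $\partial X$ for its topological boundary and $X_x$ for its fibre over $x$. A set is \emph{thin} if its interior is empty. Maps are identified with their graphs, and $1$-forms with their coefficient maps.

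\begin{defn}\label{def:pfaff}
Let $U\subseteq\R^n$ be a product of open intervals. Analytic functions $f_1,\dots,f_l$ on $U$ form a \emph{Pfaffian chain} if $\partial f_j/\partial x_i=P_{ij}(x,f_1,\dots,f_j)$ for real polynomials $P_{ij}$. For a real polynomial $P$, the function $P(x,f_1,\dots,f_l)$ is then \emph{Pfaffian} of \emph{order} $l$. Its \emph{degree} is the largest of the degrees of $P$ and the $P_{ij}$.
\end{defn}

\begin{defn}
A \emph{filtration} is a family $\Omega=(\Omega_{F,D})$ of collections of sets, indexed by positive integers $F$ (the \emph{format}) and $D$ (the \emph{degree}), and increasing in both. Each member of $\Omega_{F,D}$ is a subset of $\R^n$ for some $n\leq F$.

When the data under discussion lie in $\Omega_{F,D}$, we call a number \emph{controlled} if it is $\poly_F(D)$, and a set \emph{controlled} if it lies in $\Omega_{O_F(1),\poly_F(D)}$. Where a statement involves a number $s$ of sets, an order of differentiation $r$ or a further degree $e$, these may enter the polynomial, but never the format.

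The filtration is \emph{positive} if the following are controlled, for members of $\Omega_{F,D}$: the product and the intersection of two of them, the union of $s$ of them, and the image of one under a linear map to $\R^{n'}$ with $n'\leq F$.
\end{defn}

An operation with controlled output may be repeated $O_F(1)$ times, and the result is still controlled. We use this constantly. The bounds never depend on real parameters such as radii or coefficients.

\begin{defn}\label{def:sharp}
An o-minimal expansion $\cS$ of the real field is \emph{sharply o-minimal} if its definable sets are the members of a positive filtration $\Omega$ such that:
\begin{enumerate}[(i)]
\item zero sets of polynomials of degree at most $D$ in at most $F$ variables are controlled;
\item complements of members of $\Omega_{F,D}$ are controlled;
\item a subset of $\R$ in $\Omega_{F,D}$ has a controlled number of components.
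\end{enumerate}
We then call $\Omega$ \emph{sharp}. A filtration \emph{has cell decomposition} if, for any $s$ subsets of $\R^n$ in $\Omega_{F,D}$, there is a cell decomposition of $\R^n$ compatible with them which consists of a controlled number of controlled cells.
\end{defn}

In a sharp filtration, a set defined from members of $\Omega_{F,D}$ by a first-order formula of length $O_F(1)$ is controlled. This applies to closures, first derivatives and definable choice functions. If there is cell decomposition, then connected components and Boolean combinations of $s$ sets are controlled too.

\begin{remark}
Definition \ref{def:sharp} describes the same structures as the definitions in \cite{BNZ24,BNZ22}. The axioms there imply ours. Conversely, close $\Omega$ under the rules of \cite[\S2.1]{BNZ24}: degrees add, unions keep the format, and every other operation raises it by one. By induction on $F$, the sets of format $F$ and degree $D$ so obtained are controlled in $\Omega$, so the new filtration satisfies the axioms of \cite{BNZ24}. The main theorem of \cite{BNZ22} then gives a filtration satisfying the strongest version of the axioms.
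\end{remark}

Let $\Omega^{\alg}_{F,D}$ consist of the sets in at most $F$ variables given by sign conditions on at most $D$ polynomials of degree at most $D$. In a fixed number of variables, cylindrical decomposition and quantifier elimination have polynomial complexity, with effective exponents \cite[Chapters 11 and 14]{BPR}. So $\Omega^{\alg}$ is sharp and has cell decomposition.

\begin{defn}[\cite{Spe}]
Let $\omega$ be a nowhere vanishing $C^1$ $1$-form on an open set $U\subseteq\R^m$. A \emph{Rolle leaf} of $\omega$ is a connected $C^1$ hypersurface $L$, embedded and closed in $U$, such that $T_pL=\ker\omega(p)$ for $p\in L$, and such that each $C^1$ path $c\colon[0,1]\to U$ with both ends in $L$ satisfies $\omega(c'(t))=0$ for some $t$. The \emph{Pfaffian closure} $\cP(\cS)$ is the smallest expansion of $\cS$ in which all Rolle leaves of definable forms are definable.
\end{defn}

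\begin{remark}\label{rmk:chain}
In a Pfaffian chain, the graph of $f_j$ is a Rolle leaf of the form $\omega=dy-\sum_iP_{ij}(x,f_1(x),\dots,f_{j-1}(x),y)\,dx_i$ on $U\times\R$. Indeed, along a path $c$ put $u=y-f_j(x)$. Then $\omega(c')=u'-au$ for a continuous function $a$, and Rolle's theorem applies to $u\exp(-\int a)$.
\end{remark}

For the rest of this section, fix a sharp filtration $\Omega$. A $C^1$ submanifold $N$ is \emph{adapted} to a list of $1$-forms if, for each sublist, the rank of its restriction to $T_pN$ is independent of $p\in N$.

\begin{lemma}\label{lem:adapt}
Given $A\in\Omega_{F,D}$ and at most $2F$ forms in $\Omega_{F,D}$ defined on $A$, we can partition $A$ into $O_F(1)$ controlled $C^1$ submanifolds adapted to the forms.
\end{lemma}
\begin{proof}
Consider the points near which $A$ is a $C^1$ submanifold of dimension $\dim A$ and all the ranks are constant. They form a controlled set, which we split according to the ranks. The rest of $A$ has smaller dimension, and we repeat.
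\end{proof}

A submanifold $N$ is locally closed, so it is the increasing union, as $t\to0^+$, of the compact sets
\[
N_t=\{p\in N: |p|\leq1/t,\ \dist(p,\overline N\setminus N)\geq t\}.
\]
If $N$ is controlled then so are the $N_t$, independently of $t$.

Now let $k\leq F$. For $j=1,\dots,k$, let $L_j$ be a Rolle leaf of a form $\omega_j\in\Omega_{F,D}$ on $U_j\subseteq\R^m$. Put $L=\bigcap L_j$ and $U=\bigcap U_j$; both are $\R^m$ if $k=0$. If $N\subseteq U$ is adapted to the $\omega_j$, put $E_p=T_pN\cap\bigcap_j\ker\omega_j(p)$.

\begin{lemma}\label{lem:tangent}
Let $J$ be a maximal set of indices for which the $\omega_j$, $j\in J$, are independent on the tangent spaces of $N$. Then $N\cap L$ is open and closed in $M=N\cap\bigcap_{j\in J}L_j$, and is a $C^1$ manifold with tangent spaces $E_p$.
\end{lemma}
\begin{proof}
By transversality $M$ is a $C^1$ manifold, and by maximality its tangent spaces are the $E_p$. Each $M\cap L_j$ is closed in $M$. Near a point of it, order the coordinates so that $\ker\omega_j$ is given by $dz=\sum a_i(w,z)\,dw_i$ and $L_j$ by $z=u(w)$. Along a $C^1$ path in $M$ starting at this point, $z(t)$ and $u(w(t))$ both solve $\zeta'=\sum a_i(w(t),\zeta)w_i'(t)$. As the $a_i$ are $C^1$, the two solutions agree. So $M\cap L_j$ is open in $M$.
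\end{proof}

The next proof is Khovanskii's argument \cite{Kho}, in the form used in \cite{Spe}, with attention paid to degrees.

\begin{proposition}\label{prop:kho}
If $A\subseteq U$ lies in $\Omega_{F,D}$, then $A\cap L$ has a controlled number of connected components.
\end{proposition}
\begin{proof}
We use induction on $k+\dim A$. By Lemma \ref{lem:adapt} we may assume that $A=N$ is adapted to the $\omega_j$. Take $J$ as in Lemma \ref{lem:tangent}. If $\#J<k$, that lemma reduces us to fewer leaves. So suppose that $\#J=k$.

If $\dim N=k=0$, then $N$ is finite and some linear form maps it injectively to $\R$, so $\#N$ is controlled. If $\dim N=k>0$, then $N\cap L_1\cap\dots\cap L_{k-1}$ is a curve on whose tangent lines $\omega_k$ does not vanish. By the Rolle property each of its components meets $L_k$ at most once, and induction applies.

Finally suppose that $\dim N>k$, so that $E_p\neq0$. The set of pairs $(p,\ell)$, with $p\in N$ and $\ell$ a linear form vanishing on $E_p$, has dimension less than $\dim N+m$. So we can fix $\ell$ such that $B=\{p\in N:\ell|_{E_p}=0\}$ has dimension less than $\dim N$. Let $A_t$ be the union of $B$ and the boundary of $N_t$ in $N$. It is controlled and $\dim A_t<\dim N$. If a component $C$ of $N\cap L$ meets $N_t$, then $\ell$ attains a maximum on the compact set $C\cap N_t$, and it does so at a point of $A_t$. So the number of such $C$ is at most the number of components of $A_t\cap L$. By induction this is controlled, independently of $t$.
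\end{proof}

\section{Decomposition lemmas}\label{sec:decomp}

In this section no o-minimality is assumed. We fix a filtration $\cW$ consisting of compact sets, with the following properties.
\begin{enumerate}
\item[(W1)] $\cW$ is positive, and $\{x\in[-R,R]^n:P(x)=0\}$ is controlled whenever $n\leq F$, $\deg P\leq D$ and $R>0$.
\item[(W2)] Each $W\in\cW_{F,D}$ has a controlled number of connected components, and these are controlled.
\item[(W3)] For $W\in\cW_{F,D}$ and $\e>0$, there is a controlled thin set $Z$ in $\cW$ with $\partial W\subseteq Z^\e$.
\end{enumerate}
By (W1), the neighbourhood $W^\e=W+[-\e,\e]^n$ is controlled.

\begin{defn}\label{def:E}
A set $X\subseteq\R^n$, with $n\leq F$, lies in $\cE_{F,D}$ if for each finite $S\subseteq X$ there is a compact $K\subseteq X$ with the following property: for every $\e>0$, some $W\in\cW_{F,D}$ satisfies $S\subseteq W\subseteq K^\e$.
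\end{defn}

Clearly $\cW_{F,D}\subseteq\cE_{F,D}$, and $\cE_{F,D}$ is closed under increasing unions. Our goal is to show that $\cE$ is sharp. From here on, control refers to $\cE$ unless we say otherwise.

\begin{lemma}\label{lem:basic}
The filtration $\cE$ is positive and satisfies Definition \ref{def:sharp}(i). Each $X\in\cE_{F,D}$ has a controlled number of components, and these are controlled.
\end{lemma}
\begin{proof}
Zero sets are increasing unions of the sets in (W1). For products, unions and linear images, apply the same operation to the sets $K$ and $W$. This works for intersections too, because for compact $K_1,K_2$ and $\e>0$ we have $K_1^\eta\cap K_2^\eta\subseteq(K_1\cap K_2)^\e$ when $\eta$ is small.

Suppose that $X$ is partitioned into nonempty relatively closed sets $X_1,\dots,X_s$. For any $S$ and corresponding $K$, the compact sets $K\cap X_j$ have disjoint $\e$-neighbourhoods when $\e$ is small. Then each $W\cap(K\cap X_j)^\e$ is a union of components of $W$. Taking $S$ to meet every $X_j$ shows that $s$ is controlled. A partition with $s$ maximal is the partition into components. Taking $S\subseteq X_j$, the sets $K\cap X_j$ and $W\cap(K\cap X_j)^\e$ show that $X_j$ is controlled.
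\end{proof}

So we may use formulas of bounded length built with $\wedge$, $\vee$ and $\exists$ from members of $\cE$ and polynomial equations and inequalities. We may not yet use negation.

A sequence of sets $X_i\subseteq\R^n$ \emph{converges} to a closed set $X$ if $\dist(x,X_i)\to\dist(x,X)$ for all $x$, where $\dist(x,\emptyset)=\infty$. By the Arzel\`a--Ascoli theorem, every sequence has a convergent subsequence. The counting of cubes in the next proof goes back to Vitushkin; see \cite{YC}.

\begin{lemma}\label{lem:limit}
Suppose that the sets $X_i\in\cE_{F,D}$ converge to $X$. Then $X$ is controlled. If all the $X_i$ are thin, then so is $X$.
\end{lemma}
\begin{proof}
Let $S\subseteq X\cap[-R,R]^n$ be finite. Put $Q=[-R-1,R+1]^n$ and $K=X\cap Q$, and let $0<\e<1/2$. For large $i$ we have $X_i\cap Q\subseteq K^\e$, and there is a finite $S_1\subseteq X_i$ with $S\subseteq S_1^\e$. Choose a compact $K_1\subseteq X_i$ and $W_1\in\cW_{F,D}$ with $S_1\subseteq W_1\subseteq K_1^\e$. Then $W=W_1^\e\cap[-R,R]^n$ is controlled in $\cW$, and $S\subseteq W\subseteq K^{3\e}$. This proves the first claim.

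It follows that each finite subset of $X_i$ lies in a compact controlled subset of $X_i$: take a limit of the sets $W$ in Definition \ref{def:E} as $\e\to0$.

Now suppose that the $X_i$ are thin but that $X$ contains a cube, which after scaling we take to be $[0,1]^n$. Fix a large integer $m$. By the last paragraph, for large $i$ there is a compact controlled $K\subseteq X_i$ with $[0,1]^n\subseteq K^{1/2m}$. As $K$ is nowhere dense, some translate of the grid of mesh $1/m$ has no vertex in $K$. At least $(m-1)^n$ closed cubes of this grid lie in $[0,1]^n$, and each meets $K$. In each choose a face $\phi$ of least dimension which meets $K$. Then $\dim\phi\geq1$ and $K$ misses the relative boundary of $\phi$. So the relative interior of $\phi$ contains a component of $K\cap H$, where $H$ is the affine span of $\phi$.

There are at most $2^n(m+1)^{n-1}$ possible $H$. By Lemma \ref{lem:basic}, each $K\cap H$ has at most $b$ components, with $b$ independent of $m$. A face belongs to at most $2^n$ cubes. Hence $(m-1)^n\leq4^nb(m+1)^{n-1}$, which is false for large $m$.
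\end{proof}

Constant sequences show that closures are controlled, and that thin members of $\cE$ are nowhere dense.

\begin{lemma}\label{lem:boundary}
Let $X\in\cE_{F,D}$. There is a convergent sequence of thin sets $Z_i$, controlled in $\cW$, whose limit contains $\partial X$. In particular, $\partial X$ is contained in a controlled closed thin set.
\end{lemma}
\begin{proof}
Take increasing sequences of finite sets $S_i\subseteq X$ and $S_i'\subseteq\R^n\setminus X$ whose unions are dense in $X$ and in its complement. By Definition \ref{def:E}, some $W_i\in\cW_{F,D}$ contains $S_i$ and misses $S_i'$. By (W3), choose a thin $Z_i$ with $\partial W_i\subseteq Z_i^{1/i}$. A ball centred on $\partial X$ meets both $S_i$ and $S_i'$ for all large $i$, and so it meets $\partial W_i$. Thus the limit of any convergent subsequence of $(Z_i)$ contains $\partial X$. Now apply Lemma \ref{lem:limit}.
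\end{proof}

For $Z\subseteq\R^{n+1}$, let $G_k(Z)$ be the set of $x\in\R^n$ such that $Z_x$ contains two distinct points less than $1/k$ apart. The \emph{collision set} of $Z$ is $\col(Z)=\bigcap_k\overline{G_k(Z)}$.

\begin{lemma}\label{lem:col}
If $Z\in\cE_{F,D}$ is closed and thin, then $\col(Z)$ is controlled and thin.
\end{lemma}
\begin{proof}
The sets $G_k=G_k(Z)$ are controlled and converge to $\col(Z)$, so $\col(Z)$ is controlled. Suppose that it contains an open ball $B$. For every open ball $B'\subseteq B$, the set $G_k\cap B'$ is dense in $B'$, so it is not thin. Hence the interior of each $G_k$ is dense in $B$. For rationals $p<q$, the set $\{x:[p,q]\subseteq Z_x\}$ is closed and thin. By Baire's theorem there is $x\in\bigcap G_k$ such that $Z_x$ contains no interval. As $Z_x$ has finitely many components it is finite, contradicting $x\in\bigcap G_k$.
\end{proof}

To make the projection of $Z$ a covering, we must also remove the points at which a sheet of $Z$ comes to an end. We detect these by thickening $Z$ vertically.

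\begin{lemma}\label{lem:cover}
Let $Z\subseteq\R^n\times[-1,1]$ be a closed thin set in $\cE_{F,D}$. There is a controlled closed thin set $\Delta\subseteq\R^n$ such that, over any connected set disjoint from $\Delta$, the set $Z$ is the union of the graphs of finitely many continuous functions $\theta_1<\dots<\theta_l$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:boundary}, the boundary of $Z+(\{0\}\times[0,1/k])$ lies in a controlled closed thin set $Z_k$. Let $\Delta'$ be the limit of a convergent subsequence of the sets $\col(Z_k)$, and put $\Delta=\col(Z)\cup\Delta'$. This is controlled, closed and thin by Lemmas \ref{lem:limit} and \ref{lem:col}.

Let $x_0\notin\Delta$. As $x_0\notin\col(Z)$, there is $\rho>0$ such that distinct points of $Z_x$ are at least $\rho$ apart for all $x$ near $x_0$. So $Z_{x_0}$ is finite, say $\{y_1,\dots,y_l\}$. Let $0<\eta<\rho/2$. Since $Z$ is closed with uniformly bounded fibres, for $x$ near $x_0$ the fibre $Z_x$ lies in the union of the intervals $(y_j-\eta,y_j+\eta)$, and has at most one point in each.

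Suppose that $Z_x$ misses $(y_j-\eta,y_j+\eta)$ for $x$ arbitrarily close to $x_0$. If $1/k<\eta$, then the segment $\{x_0\}\times[y_j,y_j+1/k]$ lies in $Z+(\{0\}\times[0,1/k])$, while its translates over those $x$ miss this set. So the segment lies in $Z_k$, and $x_0\in\col(Z_k)$ for all large $k$. This contradicts $x_0\notin\Delta'$. Therefore $\#Z_x$ is locally constant off $\Delta$, and the $j$th point of $Z_x$ is continuous there.
\end{proof}

\begin{theorem}\label{thm:complement}
The members of $\cE$ form an o-minimal structure, and $\cE$ is a sharp filtration of it with cell decomposition.
\end{theorem}
\begin{proof}
It suffices to prove cell decomposition. Complements are then controlled, being unions of cells, and Lemma \ref{lem:basic} gives the rest. For subsets of $\R$, cell decomposition follows from that lemma. Assume it in dimensions up to $n$, and let $X_1,\dots,X_s\subseteq\R^{n+1}$ lie in $\cE_{F,D}$.

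After applying $y\mapsto y/\sqrt{1+y^2}$ to the last coordinate, we may suppose that the $X_j$ lie in $\R^n\times(-1,1)$ and that this strip is one of them. By Lemma \ref{lem:boundary}, a controlled closed thin set $Z\subseteq\R^n\times[-1,1]$ contains every $\partial X_j$. Take $\Delta$ from Lemma \ref{lem:cover}, and a decomposition of $\R^n$ compatible with $\Delta$.

We claim that each of its cells $C$ splits into a controlled number of controlled parts with the following property. Over each part there is a controlled number of controlled continuous functions $\theta_1<\theta_2<\cdots$, whose graphs and complementary bands are compatible with the $X_j$.

If $C$ is open then it misses $\Delta$, and Lemma \ref{lem:cover} provides functions $\theta_i$ on $C$. Their graphs are the components of $Z\cap(C\times\R)$, so both they and their number are controlled. The bands are connected and miss $\partial X_j$, so they are compatible with $X_j$. To deal with the graphs, split $C$ by applying the inductive hypothesis to $C$ and the sets $\{x\in C:(x,\theta_i(x))\in X_j\}$.

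If $C$ has dimension $d<n$, a coordinate projection $p$ maps it homeomorphically onto a cell in $\R^d$. Apply the inductive hypothesis in $\R^{d+1}$ to $p(C)\times\R$ and the images under $p\times\mathrm{id}$ of the sets $X_j\cap(C\times\R)$, and pull back. This proves the claim.

Finally, take a decomposition of $\R^n$ compatible with all the parts, and restrict the functions $\theta_i$ to its cells. The bands are controlled, as each is existentially defined from at most two graphs.
\end{proof}

\begin{remark}\label{rmk:reduct}
If a sharp filtration has cell decomposition, then so does its restriction to any reduct expanding the real field. Indeed, the restriction is sharp and components are controlled in it. We can then repeat the last proof with $Z=\bigcup\partial X_j$, and with $\Delta$ the set of points near which $Z$ is not a finite covering of the base. Both sets are now given by first-order formulas, and they are thin by o-minimality.
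\end{remark}

\section{Sharp o-minimality of the Pfaffian closure}\label{sec:closure}

Let $\Omega$ be a sharp filtration of $\cS$. We now choose $\cW$. Take $L\subseteq U\subseteq\R^m$ as in Proposition \ref{prop:kho}, a compact set $A\subseteq U$ in $\Omega_{F,D}$, a component $C$ of the compact set $A\cap L$, and a linear map $\pi\colon\R^m\to\R^n$ with $n\leq F$. We call $\pi(C)$ a \emph{piece}, and let $\cW_{F,D}$ consist of the unions of at most $D$ pieces in the same space.

If $A'\subseteq A$ is compact and controlled in $\Omega$, then $A'\cap C$ is open and closed in $A'\cap L$. Proposition \ref{prop:kho} therefore shows that
\begin{equation}\label{eq:restrict}
\pi(A'\cap C)\text{ is controlled in }\cW.
\end{equation}

\begin{proposition}\label{prop:W}
The filtration $\cW$ satisfies \textup{(W1)--(W3)}.
\end{proposition}
\begin{proof}
Pieces are connected, which gives (W2). Zero sets in cubes are controlled by Proposition \ref{prop:kho} with $k=0$. Unions and linear images are clear. The product of a Rolle leaf with $\R^{m'}$ is a Rolle leaf of the pulled back form, so a product of two pieces is a piece. The intersection $\pi_1(C_1)\cap\pi_2(C_2)$ is a linear image of the part of $C_1\times C_2$ on which $\pi_1(p_1)=\pi_2(p_2)$, and \eqref{eq:restrict} applies. This gives (W1).

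For (W3), let $W\in\cW_{F,D}$. For each of its pieces $\pi(C)$, partition $A$ into manifolds $N$ adapted to the $\omega_j$ and the differentials of the coordinates of $\pi$. By Lemma \ref{lem:tangent}, $N\cap C$ is a $C^1$ manifold on which $\pi$ has constant rank. If the rank is $n$, then $\pi(N\cap C)$ is open and so misses $\partial W$. Otherwise $\pi(N\cap C)$ has measure zero, by the constant rank theorem.

Let $Z_t$ be the union of the sets $\pi(N_t\cap C)$, taken over all pieces and all $N$ of the second kind. It is thin, and it is controlled in $\cW$ by \eqref{eq:restrict}. The $Z_t$ increase as $t\to0^+$, and their union contains the compact set $\partial W$. So $\partial W\subseteq Z_t^\e$ for small $t$.
\end{proof}

Write $\Omega^+$ for the filtration $\cE$ built from this $\cW$. By Theorem \ref{thm:complement} it is sharp and has cell decomposition. Every member of $\Omega_{F,D}$ is controlled in $\Omega^+$, by Lemma \ref{lem:adapt} and exhaustion of each $N$ by the $N_t$. So is every Rolle leaf $L$ of a form in $\Omega_{F,D}$ on an open set $U$, since $L$ is the increasing union of the sets $L\cap U_t$. We can now prove a precise version of Theorem \ref{thm:introsharp}.

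\begin{theorem}\label{thm:closure}
The Pfaffian closure $\cP(\cS)$ has a sharp filtration $\Omega^{\cP}$ with cell decomposition, in which the members of $\Omega_{F,D}$ are controlled. Moreover, all Rolle leaves of forms in $\Omega^{\cP}_{F,D}$ are controlled in $\Omega^{\cP}$.
\end{theorem}
\begin{proof}
Put $\Omega^0=\Omega$, $\Omega^{i+1}=(\Omega^i)^+$ and $\widetilde\Omega_{F,D}=\bigcup_{i\leq F}\Omega^i_{F,D}$. Every member of $\widetilde\Omega_{F,D}$ is controlled in $\Omega^F$, and $\Omega^F_{F',D'}\subseteq\widetilde\Omega_{\max(F,F'),D'}$. Hence $\widetilde\Omega$ is sharp and has cell decomposition. A Rolle leaf of a form in $\widetilde\Omega_{F,D}$ is controlled in $\Omega^{F+1}$, and so in $\widetilde\Omega$. In particular, the structure filtered by $\widetilde\Omega$ contains $\cP(\cS)$. Let $\Omega^{\cP}$ be the restriction of $\widetilde\Omega$ to $\cP(\cS)$, and use Remark \ref{rmk:reduct}.
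\end{proof}

By Remark \ref{rmk:chain}, $\R_{\mathrm{Pfaff}}$ is a reduct of the Pfaffian closure of the real field. This completes the proof of Theorem \ref{thm:introsharp}.

\section{Effective bounds for derivatives}\label{sec:jets}

For counting we need derivatives of high order, and their format must not grow with the order. Let $f=(f_1,\dots,f_q)\colon U\to\R^q$ be definable, with $U\subseteq\R^n$ open, and let $r\geq1$. Write $U_r(f)$ for the largest open set on which $f$ is $C^r$; it is dense in $U$. Write $j^rf$ for the tuple of all partial derivatives of $f$ of order at most $r$.

\begin{defn}\label{def:jets}
A sharp filtration $\Omega$ has \emph{sharp jets} if, whenever $f\in\Omega_{F,D}$ and $P$ is a real polynomial of degree at most $e$, the function $P(j^rf)\colon U_r(f)\to\R$ lies in $\Omega_{O_F(1),\poly_F(D,r,e)}$.
\end{defn}

The case in which $P$ is a single variable is the condition of \emph{sharp derivatives} in \cite{BNZ24}. We use the stronger condition because it is the one that we can pass on to Rolle leaves. It is enough to check it up to inclusion in a thin set.

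\begin{lemma}\label{lem:criterion}
Let $\Omega$ be sharp with cell decomposition. Suppose that, for all $f,r,P$ as above, the graph of $P(j^rf)$ is contained in a controlled closed thin set. Then $\Omega$ has sharp jets.
\end{lemma}
\begin{proof}
Let $Y$ be the union of such sets for $P$ and for each entry of $j^rf$. Take a cell decomposition compatible with $Y$ and the graphs of the $f_\nu$. Over each open base cell in $U$, the set $Y$ is a union of disjoint graphs of continuous functions, which we call walls. Let $V$ be the union of the open subsets of these base cells on which all walls are $C^1$. Then $V$ is controlled and dense in $U$.

Let $V'$ be a component of $V$. The map $f$ is continuous on $V'$. If $f$ is $C^k$ on $V'$ for some $k\leq r$, then the graphs over $V'$ of its derivatives of order $k$ lie in $Y$, as $U_r(f)$ is dense. Each of these derivatives is therefore a wall, and so is $C^1$. By induction $f$ is $C^r$ on $V'$, and $P(j^rf)$ and the entries of $j^rf$ are walls there. So their restrictions to $V$ are controlled.

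It remains to pass from $V$ to $U_r(f)$. Let $G_{0,\nu}$ be the graph of $f_\nu$ and, for $\beta\neq0$, let $G_{\beta,\nu}$ be the closure of the graph of $\partial^\beta f_\nu|_V$. A point of $U$ lies in $U_r(f)$ if and only if each $G_{\beta,\nu}$ with $|\beta|<r$ is the graph of a $C^1$ function over a neighbourhood of it. Indeed, in that case the identities $\partial_i(\partial^\beta f_\nu)=\partial^{\beta+e_i}f_\nu$ extend from $V$ by continuity. So $U_r(f)$ is an intersection of a controlled number of controlled sets. The graph of $P(j^rf)$ is the part over $U_r(f)$ of the closure of its graph over $V$.
\end{proof}

\begin{lemma}\label{lem:algjets}
The filtration $\Omega^{\alg}$ has sharp jets.
\end{lemma}
\begin{proof}
Each $f_\nu$ satisfies $Q_\nu(x,f_\nu(x))=0$ for a nonzero squarefree polynomial $Q_\nu(x,y)$ of controlled degree. On a dense open set, $f_\nu$ is analytic and $\partial_yQ_\nu(x,f_\nu)\neq0$. Implicit differentiation there gives $\partial^\beta f_\nu=(R/(\partial_yQ_\nu)^{2|\beta|})(x,f_\nu)$ for a polynomial $R$ of degree at most $1+2|\beta|\deg Q_\nu$. So $P(j^rf)$ agrees on a dense set with $\rho(x,f(x))$, for a rational function $\rho$ of controlled degree. Apply Lemma \ref{lem:criterion} with the closure of the graph of $\rho(x,f(x))$.
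\end{proof}

For the rest of this section, $\Omega$ is sharp with cell decomposition and sharp jets, and $\cW$ and $\Omega^+$ are as in Section \ref{sec:closure}. Fix $r$ and $P$. Given a compact $Z\subseteq\R^n\times\R^q$, call $x\in\R^n$ \emph{regular} if, over some neighbourhood of $x$, the set $Z$ is a finite (possibly empty) union of disjoint graphs of $C^r$ maps. We call these maps \emph{sheets} of $Z$.

\begin{lemma}\label{lem:sheets}
Let $Z\in\cW_{F,D}$ have a dense set of regular points. There is a closed thin set $Y$, controlled in $\Omega^+$, which contains the graph of $P(j^ru)$ for every sheet $u$ of $Z$.
\end{lemma}
\begin{proof}
Let $\pi(C)$ be a piece of $Z$, with $C\subseteq A\cap L$, and write $\pi=(x,y)$. For a manifold $N\subseteq A$ adapted to the $\omega_j$ and the $dx_i$, say that $N$ is \emph{dominant} if $dx$ maps $E_p$ onto $\R^n$. In that case let $\xi_i(p)$ be the vector in $E_p$ of least Euclidean length with $dx(\xi_i(p))=e_i$.

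We can partition $A$ into a controlled number of adapted manifolds $N=\sigma(O)$, controlled in $\Omega$, as follows. Here $O$ is open and $\sigma$ is a $C^r$ inverse of a coordinate projection, and we require the $\xi_i\circ\sigma$ to be $C^r$ when $N$ is dominant. Decompose $A$ into cells. In each cell, remove the points near which $\sigma$ is not $C^1$ or the ranks are not constant, and split by ranks. Then remove the points near which $\sigma$ or the $\xi_i\circ\sigma$ are not $C^r$. The removed set has smaller dimension, and it is controlled since $\Omega$ has sharp jets. Repeat with this set.

Let $N$ be dominant, and regard the $\xi_i$ as derivations on $N$. Write $\xi^\beta=\xi_1^{\beta_1}\cdots\xi_n^{\beta_n}$. For $|\beta|\leq r$, in the coordinates on $O$, each entry of $\xi^\beta y$ is a polynomial of degree at most $r+1$ in $j^r(\sigma,\xi_1\circ\sigma,\dots,\xi_n\circ\sigma)$. Hence the function $h_N=P((\xi^\beta y)_{|\beta|\leq r})$ on $N$ is controlled in $\Omega$. Let $Y_0$ be the union of the sets $\{(x(p),h_N(p)):p\in N\cap C\}$, over all pieces and all dominant $N$. It is controlled in $\Omega^+$.

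Suppose that $p\in N\cap C$, with $N$ dominant and $x(p)$ regular. Then $y=u\circ x$ near $p$ on $N\cap C$, for a sheet $u$. By Lemma \ref{lem:tangent} the $\xi_i$ are tangent to $N\cap C$. Differentiating repeatedly gives $\xi^\beta y=(\partial^\beta u)\circ x$ there, and so $h_N(p)=P(j^ru(x(p)))$. Thus $Y_0$ has finite fibres over regular points. It is therefore thin, and so is $Y=\overline{Y_0}$.

If $N$ is not dominant, then $x(N\cap C)$ has measure zero. So for any sheet $u$ and almost every $z$ in its domain, $(z,u(z))=\pi(p)$ for some $p$ as in the last paragraph. Then $(z,P(j^ru(z)))\in Y_0$, and the result follows by continuity.
\end{proof}

To pass to limits, we need a little convergence of derivatives. A sequence has \emph{bounded complexity} if it lies in a single $\Omega^+_{F',D'}$. In the next lemma, `after shrinking' means after passing to a subsequence and replacing the open ball $B$ by a smaller one.

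\begin{lemma}\label{lem:shrink}
Let $G_i\subseteq B$ and $h_i\colon B\to\R$ be sequences of bounded complexity.
\begin{enumerate}[(i)]
\item If each ball in $B$ meets $G_i$ for all large $i$, then after shrinking $B\subseteq G_i$ for all $i$.
\item If $\inf_{B'}|h_i|\to0$ for each ball $B'\subseteq B$, then after shrinking $h_i\to0$ uniformly. If moreover the $h_i$ are $C^r$, then after shrinking $j^rh_i\to0$ uniformly.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The sets $\partial G_i$ are thin and of bounded complexity. By Lemma \ref{lem:limit} a subsequence converges to a thin set. A closed ball in $B$ which avoids this limit misses $\partial G_i$ and meets $G_i$ for large $i$ in the subsequence, and so it lies in $G_i$.

(ii) Choose $\eta_i\to0$ so slowly that each ball in $B$ with rational centre and radius meets $\{|h_i|\leq\eta_i\}$ for all large $i$, and apply (i). If $h_i\to0$ uniformly and the $h_i$ are $C^1$, then each first partial derivative of $h_i$ satisfies the hypothesis of (ii), by the mean value theorem. Repeat this finitely many times.
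\end{proof}

\begin{theorem}\label{thm:jets}
If $\Omega$ has cell decomposition and sharp jets, then $\Omega^+$ and $\Omega^{\cP}$ have sharp jets.
\end{theorem}
\begin{proof}
Let $f\in\Omega^+_{F,D}$. The graph of $f_\nu$ is thin, so it is contained in its own boundary. By Lemma \ref{lem:boundary}, it lies in the limit of thin sets $Z_{\nu,i}\subseteq\R^{n+1}$ controlled in $\cW$. The set
\[
Z_i=\{(x,y)\in\R^n\times\R^q:(x,y_\nu)\in Z_{\nu,i}\text{ for }\nu=1,\dots,q\}
\]
is controlled in $\cW$. By o-minimality, the points regular for all the $Z_{\nu,i}$ are dense, and they are regular for $Z_i$. Let $Y_i$ be given by Lemma \ref{lem:sheets} for $Z_i$. Passing to a subsequence, we may assume that $Y_i$ converges to a set $Y$, which is controlled and thin by Lemma \ref{lem:limit}. By Lemma \ref{lem:criterion}, it suffices to show that every ball $B\subseteq U_r(f)$ contains a point $x$ with $(x,P(j^rf(x)))\in Y$.

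When $(Z_{\nu,i})_x$ is nonempty, let $u_{\nu,i}(x)$ be the least of its points nearest to $f_\nu(x)$. Consider the $x\in B$ which are regular for each $Z_{\nu,i}$, and near which each $u_{\nu,i}$ is either continuous or nowhere defined. These form a dense subset of $B$, given by a first-order formula independent of $i$. By Lemma \ref{lem:shrink}(i), after shrinking we may assume that this subset is all of $B$. For large $i$ each $Z_{\nu,i}$ has points over $B$, and then $u_i=(u_{1,i},\dots,u_{q,i})$ is a sheet of $Z_i$ over $B$.

The limit of $Z_{\nu,i}$ contains the graph of the continuous function $f_\nu|_B$. So $\inf_{B'}|u_{\nu,i}-f_\nu|\to0$ for every ball $B'\subseteq B$. By Lemma \ref{lem:shrink}(ii), after shrinking we have $j^ru_i\to j^rf$ on $B$. Since $(x,P(j^ru_i(x)))\in Y_i$ for $x\in B$, we get $(x,P(j^rf(x)))\in Y$, as required.

By induction, each $\Omega^i$ in the proof of Theorem \ref{thm:closure} has sharp jets. Hence so do $\widetilde\Omega$ and its restriction $\Omega^{\cP}$.
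\end{proof}

\section{Effective uniform parameterization}\label{sec:param}

In this section $\Omega$ is any sharp filtration with cell decomposition and sharp jets; only single derivatives will be needed. Fix $r\geq2$ and put $I=(0,1)$. For a $C^r$ map $\phi$ on $I^d$, let $\|\phi\|_r$ be the supremum of its partial derivatives of order at most $r$. If these are bounded by $M^{k}$ in each order $k$, with $M$ a positive integer, then we can cover $I^d$ by at most $(2M)^d$ open cubes of side $1/M$ and rescale, to obtain maps with $\|\cdot\|_r\leq1$. We call this \emph{subdivision}.

The induction requires families. So every map may depend on a parameter $\lambda$ in a definable set $\Lambda$. Format and degree refer to the total graph, and all other assertions are made for each $\lambda$. We omit $\lambda$ from the notation, as the following three remarks allow.

First, a cell decomposition of $\Lambda\times I^d$ decomposes all the fibres. In particular, after splitting $\Lambda$ into a controlled number of cells, a controlled family of finite sets is listed by a controlled number of controlled functions of $\lambda$. Second, maps constructed over these cells can be combined into families over $\Lambda$, padding with constant maps where necessary.

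Third, for a family $f_\lambda$ of maps on $I^d$, the sets $U_r(f_\lambda)$ and the derivatives of $f_\lambda$ of order at most $r$ form controlled families. To see this, identify a cell of $\Lambda$ with an open set and apply sharp jets to the total map $f$. Outside a controlled set of $\lambda$ of smaller dimension, the fibre of $U_r(f)$ is dense in $I^d$, and the last paragraph of the proof of Lemma \ref{lem:criterion} applies fibrewise. The remaining $\lambda$ are handled by induction on dimension.

The following lemma is the main step. Following the curves along which a derivative is nearly maximal is the method of \cite{Gro,PW}. The substitution $t\mapsto t^r$ comes from \cite{Wil15,CPW}, and the one-variable estimate \eqref{eq:monotone} is close to those of \cite{Wil15,BNZ24}. Here we show that a single finite set serves for all $y$ and all orders up to $r$, so that one power substitution is enough.

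\begin{lemma}\label{lem:onevar}
Let $f\colon I\times I^{d-1}\to[-1,1]^n$ be a family of $C^r$ maps in $\Omega_{F,D}$, with $\|f(x,\cdot)\|_r\leq1$ for all $x\in I$. There is a controlled number of controlled families of $C^r$ functions $\chi\colon I\to I$, whose images cover $I$, such that the derivatives of $f(\chi(t),y)$ of each order $k\leq r$ are bounded by $(24dr^3)^k$.
\end{lemma}
\begin{proof}
Constant functions $\chi$ satisfy the bound, so we may discard any controlled finite set of values of $x$. For $0\leq k\leq r$ put
\[
\mu_k(x)=\max_{|\beta|\leq r-k}\ \sup_y\,|\partial_x^k\partial_y^\beta f(x,y)|.
\]
Thus $\mu_0\leq1$. For $k\geq1$, let $\mathcal H_k$ be the set of coordinates of the maps $\partial_x^{k-1}\partial_y^\beta f$ with $|\beta|\leq r-k$. If $h\in\mathcal H_k$, then $h$ and its first $y$-derivatives are bounded by $\mu_{k-1}(x)$. Let $c\colon I\to I^{d-1}$ be a definable curve, and put $v(x)=h(x,c(x))$. Outside a finite set, the chain rule gives
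\begin{equation}\label{eq:chain}
|\partial_xh(x,c(x))|\leq|v'(x)|+\mu_{k-1}(x)\sum_{l=1}^{d-1}|c_l'(x)|,\qquad |v(x)|\leq\mu_{k-1}(x).
\end{equation}

\emph{Step 1: each $\mu_k$ is finite outside a finite set.} Otherwise, taking $k$ minimal, there are $h\in\mathcal H_k$ and an interval $J$ on which $\mu_{k-1}$ is bounded and $\sup_y|\partial_xh|=\infty$. Choose curves $c$, definably in a parameter $K$, with $|\partial_xh(x,c(x))|\geq K$ on $J$. The functions $v$ and $c_l$ are bounded, and have boundedly many intervals of monotonicity, uniformly in $K$. So the integral over $J$ of the right side of the first inequality in \eqref{eq:chain} is bounded independently of $K$. This is a contradiction.

The exceptional finite sets are controlled. Outside them, definable choice gives for each $h$ a controlled curve $c$ with $|\partial_xh(x,c(x))|\geq\frac12\sup_y|\partial_xh(x,y)|$. We call the resulting $v,c_1,\dots,c_{d-1}$ the \emph{test functions} of $h$.

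\emph{Step 2: we may assume that $\mu_1\leq4d$.} Consider the identity function together with the test functions of all $h\in\mathcal H_1$. They take values in $[-1,1]$. After removing a controlled finite set, on each remaining interval they are all $C^r$ and one of them, say $w$, has the largest derivative in absolute value throughout. Then $|w'|\geq1$, and $\mu_1\leq2d|w'|$ by \eqref{eq:chain}. Parameterize the interval by $x=w^{-1}(a+bt)$, where $t\in I$ and $|b|\leq2$. This preserves the hypotheses of the lemma, and the new $\mu_1$ is at most $4d$. We replace $f$ by the new map and choose its test functions afresh.

\emph{Step 3: higher derivatives.} Take a controlled finite set $\Sigma\subseteq[0,1]$, containing $0$ and $1$, as follows. On each complementary interval all $\mu_k$ are finite, and all test functions, for all $k$, are $C^2$ with first and second derivatives of constant sign (possibly zero). Let $\delta(x)=\dist(x,\Sigma)$. For a test function $w$, the function $|w'|$ is monotone on each of these intervals, so on one side of $x$ it is at least $|w'(x)|$. Hence
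\begin{equation}\label{eq:monotone}
|w'(x)|\leq\frac{2r}{\delta(x)}\sup_{|x'-x|\leq\delta(x)/r}|w(x')|.
\end{equation}
Combining this with \eqref{eq:chain} gives
\[
\mu_k(x)\leq\frac{4dr}{\delta(x)}\sup_{|x'-x|\leq\delta(x)/r}\mu_{k-1}(x').
\]
In this range $\delta(x')\geq(1-1/r)\delta(x)$, and $(1-1/r)^{2-k}\leq3$ for $2\leq k\leq r$. Starting from Step 2, induction on $k$ gives
\begin{equation}\label{eq:mu}
\mu_k(x)\leq(12dr)^k\,\delta(x)^{1-k}\qquad(1\leq k\leq r).
\end{equation}

\emph{Step 4: the power substitution.} Discard $\Sigma$ and the midpoints of the complementary intervals. Each remaining interval is the image of a function $\chi(t)=a+bt^r$, with $a\in\Sigma$, $|b|\leq1$ and $\delta(\chi(t))=|b|t^r$. Fix $y$ and $\beta$, and put $u(s)=\partial_y^\beta f(a+bs,y)$. By \eqref{eq:mu}, $|u^{(k)}(s)|\leq(12dr)^ks^{1-k}$ for $1\leq k\leq r-|\beta|$. For $1\leq j\leq r-|\beta|$, induction on $j$ gives
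\[
\frac{d^j}{dt^j}u(t^r)=\sum_{k=1}^ja_{jk}\,u^{(k)}(t^r)\,t^{rk-j},\qquad\text{with }\sum_k|a_{jk}|\leq(2r^2)^j.
\]
So this derivative is at most $(2r^2)^j(12dr)^jt^{r-j}\leq(24dr^3)^j$ in absolute value.
\end{proof}

We organize the induction on dimension as in \cite{BN21}. Call a map \emph{fibred} if its first coordinate depends only on the first variable. A bounded cell of dimension at most $d$ is the image of $I^d$ under a controlled fibred map, obtained by taking successive convex combinations of the functions that define the cell.

\begin{proposition}\label{prop:reparam}
Let $f\colon I^d\to[-1,1]^n$ be a family of maps in $\Omega_{F,D}$. There is a controlled number of controlled families of fibred maps $\phi\colon I^d\to I^d$, whose images cover $I^d$, such that $\phi$ and $f\circ\phi$ are $C^r$ with $\|\phi\|_r\leq1$ and $\|f\circ\phi\|_r\leq1$.
\end{proposition}
\begin{proof}
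We use induction on $d$, the case $d=0$ being trivial. Write the variables as $(x,y)\in I\times I^{d-1}$. If the images of a controlled number of controlled fibred maps $\psi\colon I^d\to I^d$ cover a set, then to cover that set it suffices to prove the proposition for each $(\psi,f\circ\psi)$ and compose.

First apply the inductive hypothesis with $x$ as an extra parameter, and take $\psi(x,y)=(x,\phi_x(y))$. This reduces us to the case in which $\|f(x,\cdot)\|_r\leq1$ for all $x$.

Next take a cell decomposition of $I^d$ compatible with $U_r(f)$. A cell which is not open is the image of a controlled fibred map $\kappa$ on $I^{d-1}$. We cover it by applying the inductive hypothesis to $(\kappa,f\circ\kappa)$ and adding a dummy last variable.

An open cell lies in $U_r(f)$. It is the band between functions $\theta_0<\theta_1$ over a cell $\kappa(I^{d-1})$. Apply the inductive hypothesis to $(\kappa,\theta_0\circ\kappa,\theta_1\circ\kappa)$. For each resulting $\phi$, put $\kappa_1=\kappa\circ\phi$ and
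\[
\psi(t,s)=\bigl(\kappa_1(t),\,(1-s)\theta_0(\kappa_1(t))+s\theta_1(\kappa_1(t))\bigr).
\]
These fibred maps cover the cell and satisfy $\|\psi\|_r\leq2$, and $f\circ\psi$ is $C^r$. Consider a derivative of $f\circ\psi$ of order $j\leq r$ in the last $d-1$ variables. As $\psi$ is fibred, it is a sum of at most $(d+r)^j$ terms, each the product of a $y$-derivative of $f$ and at most $j$ derivatives of coordinates of $\psi$. So it is bounded by $(2d+2r)^j$. After subdivision in the last $d-1$ variables, we are reduced to the case in which $f$ is $C^r$ on $I^d$ and $\|f(x,\cdot)\|_r\leq1$ for all $x$.

Now apply Lemma \ref{lem:onevar} to $(\mathrm{id},f)$, and subdivide the maps $(t,y)\mapsto(\chi(t),y)$.
\end{proof}

\begin{theorem}\label{thm:param}
Let $X\subseteq[-1,1]^n$ lie in $\Omega_{F,D}$, with $\dim X\leq d\leq n$. Then $X$ is the union of the images of $\poly_F(D,r)$ maps $\phi\colon I^d\to X$ of class $C^r$ with $\|\phi\|_r\leq1$. Each of these lies in $\Omega_{O_F(1),\poly_F(D,r)}$.
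\end{theorem}
\begin{proof}
Decompose $X$ into cells, write each as $\kappa(I^d)$, and apply Proposition \ref{prop:reparam} to $\kappa$.
\end{proof}

\section{Counting results}\label{sec:counting}

The remaining steps follow \cite{PW,BNZ24}. We include them so that the effectivity of the final bound can be seen directly. The use of Siegel's lemma in the interpolation step is due to Wilkie \cite{Wil15}.

\begin{lemma}\label{lem:siegel}
Let $d,g,\tau$ be positive integers and let $1\leq T\leq2^\tau$. Put
\[
c=3d+7,\qquad\delta=3(cg)^{d+1}\tau^d,\qquad b=\delta\tau,\qquad r=cgb.
\]
Suppose that $\phi\colon I^d\to\R^{d+1}$ is $C^r$ with $\|\phi\|_r\leq1$. Then $\phi(I^d)(g,T)$ lies in at most $(d(d+1)\delta)^d$ algebraic hypersurfaces of degree at most $(d+1)\delta$.
\end{lemma}
\begin{proof}
Consider the $N=\delta^{d+1}$ monomials of degree less than $\delta$ in each variable. Their compositions with $\phi$ have derivatives of order $j\leq r$ bounded by $((d+1)\delta)^j$. Cut $I^d$ into cubes of side $1/(d(d+1)\delta)$, fix one, and rescale it to $[-1,1]^d$. The derivatives of order $j$ are now at most $(2d)^{-j}$. So each composition is within $2^{-r}$ of its Taylor polynomial of degree $r-1$ at the origin. That polynomial has at most $r^d$ coefficients, all bounded by $1$.

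Put $\Theta=2^{(d+2)b}$, so that $N2^b\leq\Theta\leq2^{r-1}$. There are $2^{bN}$ combinations of our monomials with coefficients in $\{0,\dots,2^b-1\}$. Their vectors of Taylor coefficients lie in $[-\Theta,\Theta]^{r^d}$, which is covered by at most $2^{2r^{d+1}}$ boxes of side $2^{-r}$. Since $bN=3r^{d+1}$, two of the vectors lie in the same box. Subtracting gives a nonzero integer polynomial $P$, with coefficients less than $2^b$ in absolute value, such that on our cube
\[
|P\circ\phi|\leq(r^d+\Theta)2^{-r}\leq2^{1+(d+2)b-r}<2^{-(2d+3)gb}.
\]
If $x\in\R^{d+1}(g,T)$, then $P(x)$ has degree at most $g$ and height at most $\Theta T^{(d+1)\delta}\leq2^{(2d+3)b}$. A nonzero algebraic number of degree at most $g$ and height at most $H$ has absolute value at least $H^{-g}$; see \cite[Chapter 3]{Wal} for both facts. So $P$ vanishes at every such $x$ in the image of the cube.
\end{proof}

\begin{theorem}\label{thm:count}
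Let $\Omega$ be a sharp filtration with cell decomposition and sharp jets. For $X\in\Omega_{F,D}$ and $g,T\geq1$,
\[
\#X^{\trans}(g,T)\leq\poly_F(D,g,\log T).
\]
\end{theorem}
\begin{proof}
We may take $g$ to be an integer. In this proof, controlled quantities may also depend polynomially on $g$ and $\log T$. Split $X\subseteq\R^n$ according to which coordinates exceed $1$ in absolute value, and invert those coordinates. This preserves heights and degrees, and sends points of $X^{\trans}$ into the transcendental parts of the images. So we may assume that $X\subseteq[-1,1]^n$.

For $k=n,\dots,0$, we find a set $V_k\supseteq X^{\trans}(g,T)$ of dimension at most $k$ which is controlled in $\Omega^{\alg}$. This suffices, since $\#V_0$ is then controlled. Take $V_n=\R^n$. Given $V_k$ with $k\geq1$, decompose it into semialgebraic cells, and put those of dimension less than $k$ into $V_{k-1}$.

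Let $C$ be a cell of dimension $k$, and let $p$ be a coordinate projection mapping it homeomorphically onto an open subset of $\R^k$. Let $Y$ be the set $p(X\cap C)$ with its interior removed. Then $Y$ is controlled and $\dim Y<k$. If $x\in X\cap C$ and $p(x)\notin Y$, then a small ball about $p(x)$ lifts to a connected semialgebraic subset of $X\cap C$, so $x\in X^{\alg}$. Hence $p$ maps $C\cap X^{\trans}(g,T)$ into $Y(g,T)$.

Some nonzero polynomial $P$ of controlled degree vanishes on $Y(g,T)$. For $k=1$ this holds because $\#Y$ is controlled. For $k\geq2$, apply Theorem \ref{thm:param} to $Y$, with $d=k-1$ and with $r$ as in Lemma \ref{lem:siegel} for $\tau=1+\lceil\log_2T\rceil$. Then multiply the polynomials which that lemma gives for all the charts. Put $\{x\in C:P(p(x))=0\}$, which has dimension less than $k$, into $V_{k-1}$.
\end{proof}

We now reach the main result. Let $\Omega^{\cP}$ be the filtration given by Theorem \ref{thm:closure} for $\Omega=\Omega^{\alg}$.

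\begin{corr}\label{cor:main}
Every set $X$ definable in the Pfaffian closure of the real field lies in some $\Omega^{\cP}_{F,D}$. For such $X$, and all $g,T\geq1$,
\[
\#X^{\trans}(g,T)\leq(D+g+\log T)^{\gamma},
\]
where $\gamma$ is effectively computable from $F$ alone. The conclusion of Theorem \ref{thm:param} also holds for $\Omega^{\cP}$, with effective bounds.
\end{corr}
\begin{proof}
By Theorem \ref{thm:closure}, Lemma \ref{lem:algjets} and Theorem \ref{thm:jets}, the filtration $\Omega^{\cP}$ is sharp and has cell decomposition and sharp jets. All its bounds are computed from those of $\Omega^{\alg}$, which are effective. Apply Theorems \ref{thm:param} and \ref{thm:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
By Remark \ref{rmk:chain} and at most $F$ applications of the last statement of Theorem \ref{thm:closure}, each $f$ is controlled in $\Omega^{\cP}$. The set defined by $\Phi$ is a union of cells in a decomposition compatible with the sets $\{f=0\}$ and $\{f>0\}$, so it is controlled. There are at most $F$ quantifiers, so $X$ is controlled too. Apply Corollary \ref{cor:main}.
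\end{proof}

\begin{remark}
Since components are controlled in $\Omega^{\cP}$, the corollary also applies to the implicitly defined surfaces of \cite{JT}. Indeed, over a cell, the graph of a continuous nonsingular solution of a Pfaffian system is a component of the set of all nonsingular solutions over that cell. The same proof gives the polylogarithmic bound in $\cP(\cS)$ whenever $\cS$ has a sharp filtration with cell decomposition and sharp jets. We do not know whether the hypothesis on jets can be dropped for a general $\cS$. For analytically generated structures, and their expansions by the exponential function, \cite{BCN} obtains the bound without it.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{Bin} G. Binyamini, \emph{Log-Noetherian functions}, arXiv:2405.16963.

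\bibitem{BCN} G. Binyamini, O. Carmon and D. Novikov, \emph{Logarithmic--exponential preparation in sharply o-minimal structures}, arXiv:2609.20668.

\bibitem{BJST} G. Binyamini, G. O. Jones, H. Schmidt and M. E. M. Thomas, \emph{An effective Pila--Wilkie theorem for sets definable using Pfaffian functions, with some diophantine applications}, arXiv:2301.09883.

\bibitem{BN19} G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of Math. (2) \textbf{190} (2019), 145--248.

\bibitem{BN21} G. Binyamini and D. Novikov, \emph{The Yomdin--Gromov algebraic lemma revisited}, Arnold Math. J. \textbf{7} (2021), 419--430.

\bibitem{BN22} G. Binyamini and D. Novikov, \emph{Tameness in geometry and arithmetic: beyond o-minimality}, Proceedings of the ICM 2022, EMS Press.

\bibitem{BNZ22} G. Binyamini, D. Novikov and B. Zak, \emph{Sharply o-minimal structures and sharp cellular decomposition}, arXiv:2209.10972.

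\bibitem{BNZ24} G. Binyamini, D. Novikov and B. Zak, \emph{Wilkie's conjecture for Pfaffian structures}, Ann. of Math. (2) \textbf{199} (2024), 795--821; section numbers refer to arXiv:2202.05305.

\bibitem{BV} G. Binyamini and N. Vorobjov, \emph{Effective cylindrical cell decompositions for restricted sub-Pfaffian sets}, Int. Math. Res. Not. (2022), 3493--3510.

\bibitem{Car} O. Carmon, \emph{Analytically generated sharply o-minimal structures}, arXiv:2604.06144.

\bibitem{CPW} R. Cluckers, J. Pila and A. J. Wilkie, \emph{Uniform parameterization of subanalytic sets and diophantine applications}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020), 1--42.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge Univ. Press, 1998.

\bibitem{Gab} A. Gabrielov, \emph{Relative closure and the complexity of Pfaffian elimination}, in Discrete and computational geometry, Algorithms Combin. 25, Springer, 2003.

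\bibitem{Gro} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque \textbf{145--146} (1987), 225--240.

\bibitem{JT} G. O. Jones and M. E. M. Thomas, \emph{Effective Pila--Wilkie bounds for unrestricted Pfaffian surfaces}, arXiv:1804.08232.

\bibitem{Kho} A. G. Khovanskii, \emph{Fewnomials}, Transl. Math. Monogr. 88, Amer. Math. Soc., 1991.

\bibitem{LR} J.-M. Lion and J.-P. Rolin, \emph{Volumes, feuilles de Rolle de feuilletages analytiques et th\'eor\`eme de Wilkie}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{7} (1998), 93--112.

\bibitem{PW} J. Pila and A. J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006), 591--616.

\bibitem{Spe} P. Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999), 189--211.

\bibitem{Wal} M. Waldschmidt, \emph{Diophantine approximation on linear algebraic groups}, Grundlehren Math. Wiss. 326, Springer, 2000.

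\bibitem{Wil99} A. J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. (N.S.) \textbf{5} (1999), 397--421.

\bibitem{Wil15} A. J. Wilkie, \emph{Rational points on definable sets}, in O-minimality and diophantine geometry, London Math. Soc. Lecture Note Ser. 421, Cambridge Univ. Press, 2015.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
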